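\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{realprob}{The Realisation Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Nov}{\widehat{\F\Gamma}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rips}{\mathcal R}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Groups of type $FP$ that are not of type $FH_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a group with a finite free resolution over $\Z$ that has no free
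cocompact action on a connected complex with trivial first and second homology.
Hence, for every $n\geq 3$ and over every non-zero commutative ring, type $FP_n$
is strictly weaker than Bestvina and Brady's type $FH_n$. We obtain continuum
many such groups, and none of them is the quotient of a finitely presented group
by a superperfect normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Wall \cite{Wal}, finiteness conditions on groups have come in
pairs. One may ask for a space with finitely many orbits of cells, or for a
resolution by finitely generated modules. For a finitely presented group the
resulting conditions $F_n$ and $FP_n$ agree. Bestvina and Brady \cite{BB} showed
that they differ in general, by finding groups of type $FP$ that are not finitely
presented.

Their groups still act freely and cocompactly on good spaces, which are acyclic
but not simply connected. Accordingly, they called a group \emph{of type $FH_n$}
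if it acts freely and cocompactly on a complex whose reduced homology vanishes in
degrees less than $n$. The cellular chains of such a complex show that the group
is of type $FP_n$. One is left with the following problem.

\begin{realprob}
Is every group of type $FP_n$ of type $FH_n$? Does every group with a finite free
resolution act freely and cocompactly on an acyclic complex?
\end{realprob}

The first question has a positive answer for $n\leq 2$, and for finitely
presented groups. The case $n=2$ provides the homological Cayley complexes on
which Brady, Kropholler and Soroko \cite{BKS} base their theory of homological
Dehn functions.

Many infinitely presented groups of type $FP_n$ are now known. Leary \cite{Lea}
constructed continuum many groups $G_L(S)$ of type $FP$, and they form continuum
many quasi-isometry classes \cite{KLS}. Other examples come from graphical small
cancellation \cite{BL}. There are simple examples of type $FP_\infty$ \cite{LSW},
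and uncountably many residually finite examples of type $FP$ \cite{Van}.
Bartholdi and Mikhailov \cite{BM} have recently embedded every countable group in
a group of type $FP_n$, extending Leary's theorem for $n=2$ \cite{Lea2}. To our
knowledge, however, the Realisation Problem has remained open for every
$n\geq 3$. We answer both of its questions negatively. Recall that a group is of
type $FL$ if $\Z$ has a finite length resolution by finitely generated free
modules over its group ring.

\begin{theorem}\label{thm:main}
There is a group $G$ of type $FL$ which is not of type $FH_3(R)$ for any non-zero
commutative ring $R$. More generally, $G\times Q$ is not of type $FH_3(R)$ for
any finitely generated torsion-free group $Q$.
\end{theorem}

Taking $Q$ to be one of Leary's groups gives many examples.

\begin{corollary}\label{cor:many}
There are continuum many isomorphism classes of groups of type $FL$ that are not
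of type $FH_3$.
\end{corollary}

A group is of type $FP_2$ exactly when it is the quotient of a finitely presented
group by a perfect normal subgroup. The analogous description fails in the next
degree. Here $P$ is \emph{superperfect} if $H_1(P;\Z)=H_2(P;\Z)=0$.

\begin{corollary}\label{cor:covers}
The group $G$ is not the quotient of a finitely presented group by a superperfect
normal subgroup. In particular, it is not the quotient of a group of type $F$ by
an acyclic normal subgroup.
\end{corollary}

The example also shows that the conditions $FH_n$ lack a basic closure property
enjoyed by $F_n$ and $FP_n$.

\begin{corollary}\label{cor:hnn}
There is a group that acts freely and cocompactly on an acyclic complex, and has
an HNN extension over a finitely generated right-angled Artin group that is not
of type $FH_3$.
\end{corollary}

Our method comes from the study of Leary's groups in \cite{BKS}. These groups act
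on cube complexes with a height function, and the loops in the links at each
height give a family of relations. The principle behind \cite{BKS} is that
homological fillings hardly notice these relations when the links have trivial
first homology, whereas a loop of length $n$ can only detect the relations at
height $O(n)$. Lower bounds are then obtained by projecting to the link of a
single vertex.

We use the same principle with two changes. First, our link is an infinite
acyclic mapping telescope, in which every loop at one stage is a product of
commutators of loops at the next. Secondly, we twist the height function along
the telescope by a hyperbolic matrix. The twist does not affect the homological
finiteness of the group, but it moves the $k$th stage to distance about $17^k$. A
$2$-cycle obtained by coning off stage zero is then detected, throughout a ball
of that radius, by a nilpotent group of class at most $4^k$. On the other hand,
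we prove that for a group of type $FH_3$ satisfying a condition on Novikov
homology, a nilpotent group of class $c$ cannot detect such a cycle throughout a
ball of radius $Cc^2$, where $C$ is a constant. Since $16<17$, the two statements
are incompatible.

Several other ingredients are borrowed. We use the basic construction of Davis
\cite{Dav} in place of Morse theory, and the chain endomorphisms of Bieri and
Renz \cite{BR} in the form provided by Sikorav's Novikov homology \cite{Sik}. The
induction along a central series is in the tradition of Stallings \cite{Sta} and
Dwyer \cite{Dwy}; it resembles the improvement of approximate representations in
\cite{DGLT}. The difference between perfect and locally perfect groups, which our
telescope exploits, is familiar from the plus construction \cite{HV}.

The paper is organised as follows. Section~\ref{sec:prelim} recalls finiteness
properties and Novikov homology. In Section~\ref{sec:obstruction} we prove the
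obstruction to being of type $FH_3$ (Theorem~\ref{thm:obstruction}). In
Section~\ref{sec:construction} we construct $G$ and show that it is of type $FL$.
In Section~\ref{sec:link} we project to the link and prove
Theorem~\ref{thm:main}. Section~\ref{sec:con} contains the proofs of the
corollaries and some questions.

\section{Finiteness properties and Novikov homology}\label{sec:prelim}

\subsection{Finiteness properties of groups}

A \emph{$\Gamma$-complex} is a CW complex on which $\Gamma$ acts by permuting
cells, in such a way that the stabiliser of each cell fixes it pointwise. It is
\emph{cocompact} if there are finitely many orbits of cells. Homology has
coefficients in $\Z$ unless others are shown.

\begin{definition}[Type $FH_n$, \cite{BB}]
Let $R$ be a non-zero commutative ring. A group $\Gamma$ is of \emph{type
$FH_n(R)$} if there is a non-empty free cocompact $\Gamma$-complex $Y$ with
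$\widetilde H_i(Y;R)=0$ for all $i<n$. We omit $R$ when $R=\Z$.
\end{definition}

\begin{lemma}\label{lem:normal}
If $\Gamma$ is of type $FH_3(R)$, then it is of type $FH_3(\F)$ for some field
$\F$. This is witnessed by a complex $Y$ of dimension at most $3$, with vertex
set $\Gamma$, whose $2$-cells are attached along edge paths.
\end{lemma}

\begin{proof}
The augmented chain complex of a witness $Y$ consists of free $R$-modules and is
exact in degrees at most $2$. It therefore splits in these degrees, and stays
exact there after tensoring with a residue field $\F$ of $R$. Now pass to the
$3$-skeleton, collapse a maximal tree in $\Gamma\backslash Y$, and homotope the
attaching maps.
\end{proof}

We use the following standard facts about actions.

\begin{proposition}\label{prop:serre}
Let $U$ be an acyclic cocompact $\Gamma$-complex.
\begin{enumerate}
\item If all cell stabilisers are of type $FL$, then so is $\Gamma$
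\cite[\S1]{Ser}.
\item If all cell stabilisers are of type $F$, then $\Gamma$ acts freely and
cocompactly on a complex homotopy equivalent to $U$. This follows by rebuilding
the Borel construction \cite[\S6.1]{Geo}.\qed
\end{enumerate}
\end{proposition}

\subsection{Novikov homology}

Fix a field $\F$ and a homomorphism $\chi\colon\Gamma\to\Z$. We call $\chi(g)$
the \emph{level} of $g$.

\begin{definition}[Novikov ring]
The ring $\Nov$ consists of the formal sums $\sum_g\lambda_g g$, with
$\lambda_g\in\F$, having only finitely many non-zero terms below any given level.
We regard it as a right module for each subgroup of $\Gamma$.
\end{definition}

\begin{lemma}\label{lem:novikov}
Let $E$ be a subgroup of $\Gamma$.
\begin{enumerate}
\item If $E$ has a central element of level $1$, then $H_*(E;\Nov)=0$.
\item Let $U$ be a connected $E$-complex in which every cell stabiliser has a
central element of level $1$. Then $H_i(E;\Nov)=0$ for $i\leq 1$. If $U$ is
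acyclic, then $H_*(E;\Nov)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $z$ is central in $E$, multiplication by $1-z$ induces zero on homology. If
$\chi(z)=1$, then $1-z$ has inverse $1+z+z^2+\cdots$ in $\Nov$. This proves (1).

For (2) we use the two spectral sequences of equivariant homology
\cite[VII.7]{Bro}. The one involving stabilisers shows, by (1), that
$H^E_*(U;\Nov)=0$. The other shows that $H_i^E(U;\Nov)\to H_i(E;\Nov)$ is onto
for $i\leq1$, and is an isomorphism for all $i$ when $U$ is acyclic.
\end{proof}

\section{An obstruction to type \texorpdfstring{$FH_3$}{FH3}}
\label{sec:obstruction}

Throughout this section, $\Gamma$ is a torsion-free group with a fixed finite
generating set, word length $|\cdot|$, and left invariant word metric. We assume
that $\chi\colon\Gamma\to\Z$ takes values in $\{-1,0,1\}$ on the generators, so
that it is $1$-Lipschitz. We write
\[
\Gamma(r,t)=\{g\in\Gamma : |g|\leq r,\ \chi(g)\geq t\}.
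\]
Our standing hypotheses are that $\Gamma$ is of type $FH_3(\F)$ and that
\begin{equation}\label{eq:nov}
H_i(\Gamma;\Nov)=0\qquad\text{for } i\leq 2.
\end{equation}

Let $Y$ be as in Lemma~\ref{lem:normal}, and put $C_i=C_i(Y;\F)$. For a cell
$\sigma$, let $V(\sigma)\subset\Gamma$ be the vertex set of the smallest
subcomplex containing $\sigma$. Choose a \emph{position} in $V(\sigma)$ for each
$\sigma$, equivariantly. The \emph{level} of a cell is the level of its position.

\subsection{Pushing chains upwards}

The following is a form of the criterion of Bieri and Renz \cite{BR}.

\begin{lemma}\label{lem:push}
There are $\F\Gamma$-linear maps $h\colon C_i\to C_{i+1}$, for $0\leq i\leq 2$,
such that $\theta=\id-\partial h-h\partial$ raises levels. That is, if $\sigma$
has dimension at most $2$, then each cell occurring in $\theta\sigma$ has greater
level than $\sigma$.
\end{lemma}

\begin{proof}
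The sequence $C_3\to C_2\to C_1\to C_0\to\F\to0$ is exact. By \eqref{eq:nov}, the
complex of free modules $\Nov\otimes_{\F\Gamma}C_*$ is exact in degrees at most
$2$. It therefore admits maps $\hat h$ with $\partial\hat h+\hat h\partial=\id$
in these degrees. Use the cells positioned at $1$ as bases, and obtain $h$ by
discarding the terms of level greater than $N$ from the finitely many matrix
entries of $\hat h$. The entries of
$\theta=\partial(\hat h-h)+(\hat h-h)\partial$ then involve only terms of
positive level, once $N$ is large.
\end{proof}

Note that $\theta$ commutes with $\partial$. By cocompactness there is an integer
$b\geq1$ such that:
\begin{enumerate}
\item[(B1)] every set $V(\sigma)$ has diameter at most $b$;
\item[(B2)] if $\dim\sigma\leq2$, then every cell occurring in $h\sigma$ or
$\theta\sigma$ is positioned within distance $b$ of the position of $\sigma$.
\end{enumerate}

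\subsection{Flat connections}

\begin{definition}[Connection, curvature]
Let $B$ be a group. A \emph{$B$-connection} on a complex is a function $\omega$
from its oriented edges to $B$ that sends opposite edges to inverse elements. The
\emph{holonomy} of an edge path is the product of the values of $\omega$ along
it. The \emph{curvature} on a $2$-cell is the holonomy of its attaching path, and
$\omega$ is \emph{flat} on the cell if the curvature is trivial.
\end{definition}

A connection that is flat on all $2$-cells determines a map to $K(B,1)$, up to
homotopy. Every map to $K(B,1)$ arises in this way, and the correspondence is
compatible with restriction to subcomplexes.

\begin{definition}[$\F$-nilpotent]
A group $B$ is \emph{$\F$-nilpotent of length $c$} if it has a central series
$B=B_1\geq B_2\geq\dots\geq B_{c+1}=1$ in which each quotient $B_j/B_{j+1}$ is
the additive group of an $\F$-vector space.
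\end{definition}

The next lemma is the step that needs a space, and not merely a chain complex.

\begin{lemma}\label{lem:bianchi}
Let $\rho$ be a $3$-cell of $Y$, and let $Y_\rho$ be the $2$-skeleton of the
smallest subcomplex containing it. Suppose that a $B$-connection has curvature in
$B_j$ on every $2$-cell of $Y_\rho$, and let $\kappa$ be this curvature modulo
$B_{j+1}$. Then $\kappa(\partial\rho)=0$.
\end{lemma}

\begin{proof}
The attaching map of $\rho$ is a sphere in $Y_\rho$. Its class in
$\pi_2(Y_\rho,Y_\rho^{(1)})$ is a product of translates of $2$-cells
$\sigma_i^{\epsilon_i}$, where $\partial\rho=\sum_i\epsilon_i\sigma_i$. The
corresponding product of conjugates of attaching paths is trivial in
$\pi_1(Y_\rho^{(1)})$. Take its holonomy. Since $B_j/B_{j+1}$ is central in
$B/B_{j+1}$, we obtain $\sum_i\epsilon_i\kappa(\sigma_i)=0$.
\end{proof}

We can now extend flat connections downwards, with control on what is lost.

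\begin{proposition}\label{prop:extend}
Let $B$ be $\F$-nilpotent of length $c$. Let $r\geq0$ and $u\leq t$ be integers,
and put $m=t-u+4bc$. Suppose that the $B$-connection $\omega$ on $Y$ is flat on
every $2$-cell positioned in $\Gamma\big(r+bc(m+1),\,t\big)$. Then there is a
$B$-connection $\omega'$ on $Y$ that is flat on every $2$-cell positioned in
$\Gamma(r,u)$, and agrees with $\omega$ on all edges of level at least $t+2bc$.
\end{proposition}

\begin{proof}
For $0\leq j\leq c$ put
\[
r_j=r+b(c-j)(m+1),\qquad u_j=u-2b(c-j),\qquad t_j=t+2bj.
\]
We construct connections $\omega_j$ such that:
\begin{enumerate}
\item[(a)] $\omega_j$ has curvature in $B_{j+1}$ on every $2$-cell positioned in
$\Gamma(r_j,u_j)$;
\item[(b)] $\omega_j=\omega$ on all edges of level at least $t_j-b$.
\end{enumerate}
We may take $\omega_0=\omega$, and $\omega'=\omega_c$ will be as required.

Suppose that $\omega_j$ has been constructed and that $j<c$. Define an
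$\F$-linear map $\kappa\colon C_2\to B_{j+1}/B_{j+2}$ to be the curvature of
$\omega_j$ on the cells positioned in $\Gamma(r_j,u_j)$, and zero on all other
cells. By (b), (B1) and the hypothesis on $\omega$,
\begin{equation}\label{eq:high}
\kappa(\sigma)=0\quad\text{for every $2$-cell $\sigma$ of level at least $t_j$.}
\end{equation}
By (a), (B1) and Lemma~\ref{lem:bianchi},
\begin{equation}\label{eq:closed}
\kappa(\partial\rho)=0\quad\text{for every $3$-cell $\rho$ positioned in
$\Gamma(r_j-b,u_j+b)$.}
\end{equation}
Define a $1$-cochain $\eta$ by $\eta(e)=\sum_{i=0}^{m-1}\kappa(h\theta^ie)$. For
each $2$-cell $\sigma$ we have the telescoping identity
\[
\sigma-\theta^m\sigma
=\partial\sum_{i=0}^{m-1}h\theta^i\sigma+\sum_{i=0}^{m-1}h\theta^i\partial\sigma.
\]
Suppose that $\sigma$ is positioned in $\Gamma(r_{j+1},u_{j+1})$. The cells of
$\theta^m\sigma$ have level at least $u_{j+1}+m\geq t+2bc$, so
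$\kappa(\theta^m\sigma)=0$ by \eqref{eq:high}. For $i<m$, the cells of
$h\theta^i\sigma$ are positioned in
\[
\Gamma(r_{j+1}+mb,\ u_{j+1}-b)=\Gamma(r_j-b,\ u_j+b),
\]
so $\kappa(\partial h\theta^i\sigma)=0$ by \eqref{eq:closed}. Hence
$\kappa(\sigma)=\eta(\partial\sigma)$. Also, \eqref{eq:high} and (B2) show that
$\eta$ vanishes on edges of level at least $t_j+b=t_{j+1}-b$.

Fix an orientation of each edge $e$, and lift $\eta(e)$ to an element
$\tilde\eta(e)\in B_{j+1}$, choosing the lift $1$ when $\eta(e)=0$. Put
$\omega_{j+1}(e)=\omega_j(e)\tilde\eta(e)^{-1}$. By centrality, the curvature of
$\omega_{j+1}$ on a cell $\sigma$ as above is
$\kappa(\sigma)-\eta(\partial\sigma)=0$ modulo $B_{j+2}$. Thus (a) and (b) hold
for $j+1$.
\end{proof}

\subsection{Cycles in Rips complexes}

We now remove $Y$ from the statement. For $D\subset\Gamma$, the \emph{Rips
complex} $\Rips_\ell(D)$ is the simplicial complex whose simplices are the finite
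non-empty subsets of $D$ of diameter at most $\ell$. Chains are oriented
simplicial chains with coefficients in $\F$.

\begin{theorem}\label{thm:obstruction}
Suppose that $\Gamma$ is of type $FH_3(\F)$ and satisfies \eqref{eq:nov}. For
every $\ell_0\geq1$ there are integers $\ell\geq\ell_0$ and $C\geq1$ with the
following property.

Let $c\geq1$, and let $B$ be $\F$-nilpotent of length $c$. Let $Z$ be a $3$-chain
in $\Rips_{\ell_0}(\Gamma(c^2,0))$ whose boundary lies in
$\Rips_{\ell_0}(\Gamma(c^2,Cc))$. Then every continuous map
\[
f\colon\Rips_\ell\big(\Gamma(Cc^2,c)\big)\longrightarrow K(B,1)
\]
satisfies $f_*[\partial Z]=0$ in $H_2(B;\F)$.
\end{theorem}

\begin{proof}
Let $\Delta$ be the full simplex with vertex set $\Gamma$. As $\Gamma$ is
torsion-free, $C_*(\Delta;\F)$ is a free resolution of $\F$. By induction on
skeleta there is an equivariant cellular map $\alpha\colon Y\to\Delta$ carrying
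each cell $\sigma$ into the simplex spanned by $V(\sigma)$. By exactness of $C_*$
there is an equivariant chain map $\beta\colon C_i(\Delta;\F)\to C_i$, for
$i\leq3$, which is the identity in degree $0$. There is also an equivariant chain
homotopy $P$ with $\id-\alpha_\sharp\beta=\partial P+P\partial$ in degrees at
most $2$.

The complex $\Rips_{\ell_0}(\Gamma)$ has finitely many orbits of simplices. We
may therefore enlarge $b$ so that $b\geq\ell_0$ and the following holds for each
simplex $\Sigma$ of $\Rips_{\ell_0}(\Gamma)$. Whenever $\beta\Sigma$ or $P\Sigma$
is defined, all vertices of the cells occurring in it are within distance $b$ of
every vertex of $\Sigma$. Here the vertices of a cell $\sigma$ of $Y$ are the
elements of $V(\sigma)$. Put $\ell=2b$ and $C=11b^2$.

For $D\subset\Gamma$, let $Y[D]$ be the subcomplex formed by the cells $\sigma$
with $V(\sigma)\subset D$. Then $\alpha(Y[D])\subset\Rips_\ell(D)$. Consider
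\[
Y_0=Y[\Gamma(Cc^2,c)],\qquad Y_1=Y[\Gamma(c^2+b,-b)],\qquad
Y_2=Y[\Gamma(c^2+b,Cc-b)].
\]
We have $Y_2\subset Y_0\cap Y_1$. Represent $f\alpha\colon Y_0\to K(B,1)$ by a
flat connection $\omega$, and extend $\omega$ arbitrarily to the other edges of
$Y$. It is flat on every $2$-cell positioned in $\Gamma(Cc^2-b,c+b)$.

We apply Proposition~\ref{prop:extend} with $r=c^2+b$, $t=c+b$ and $u=-b$. Then
$m\leq7bc$, and so
\[
r+bc(m+1)\leq10b^2c^2\leq Cc^2-b,\qquad t+2bc\leq4bc\leq Cc-b.
\]
We obtain a connection that is flat on $Y_1$ and agrees with $\omega$ on $Y_2$.
Thus $f\alpha|_{Y_2}$ extends, up to homotopy, over $Y_1$.

Let $z=\partial Z$. The cycle $\beta z$ lies in $Y_2$ and bounds the chain
$\beta Z$ in $Y_1$. Hence $(f\alpha)_*[\beta z]=0$. Finally,
$z-\alpha_\sharp\beta z=\partial Pz$, and $Pz$ lies in
$\Rips_\ell(\Gamma(c^2+b,Cc-b))$, which is contained in the domain of $f$.
Therefore $f_*[z]=0$.
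\end{proof}

\section{Twisted heights and the construction of \texorpdfstring{$G$}{G}}
\label{sec:construction}

\subsection{An acyclic telescope}\label{sec:telescope}

Let $F$ be the free group on $x,y$, and define $\psi\colon F\to F$ by
\[
\psi(x)=xyx^{-1}y^{-1},\qquad\psi(y)=xy^{-1}x^{-1}y.
\]
These two elements do not commute, so they freely generate a free group and
$\psi$ is injective. Thus $\psi^k(x)$ and $\psi^k(y)$ are non-trivial, and have
length at most $4^k$.

Let $M$ be the bi-infinite mapping telescope of $\psi$. It consists of a rose
$\Theta_j$ with fundamental group $F$ for each $j\in\Z$, and a mapping cylinder
of $\psi$ from each $\Theta_j$ to $\Theta_{j+1}$. Let $\tau$ be the translation
of $M$ taking $\Theta_j$ to $\Theta_{j+1}$, and let $M_{[i,j]}$ be the part of
$M$ between $\Theta_i$ and $\Theta_j$. Then $M_{[i,j]}$ deformation retracts onto
$\Theta_j$. Since $\psi$ is zero on first homology, $M$ is acyclic.

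The quotient $M/\la\tau\ra$ is a finite presentation complex. Give it its third
barycentric subdivision and lift this triangulation to $M$. Then $M$ is a flag
$2$-complex in which all $\Theta_j$ and $M_{[i,j]}$ are full subcomplexes. A
vertex $v$ has \emph{stage} $k(v)=j$ if it lies in
$M_{[j,j+1]}\smallsetminus\Theta_{j+1}$. Adjacent vertices have stages differing
by at most $1$, and $k(\tau v)=k(v)+1$.

Let $M^+$ be obtained from $M$ by attaching a cone on $\Theta_j$, with apex
$s_j$, for each $j$. This is again a flag $2$-complex. We put $k(s_j)=j$.

\subsection{Right-angled Artin groups and chambers}

We use the following standard properties of a right-angled Artin group $A$; see
\cite{Cha,Sag}. They do not require the generating set to be finite.
\begin{enumerate}
\item[(A1)] A subset of the generators generates an isometrically embedded
right-angled Artin subgroup. Each left coset of this subgroup has a unique
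shortest element. It is the only element of the coset that cannot be shortened by
right multiplication by a generator of the subgroup or its inverse.
\item[(A2)] The generators $u$ such that some geodesic word for $g$ begins with
$u^{\pm1}$ commute pairwise. We denote the set of these generators by $I(g)$. The
same holds for last letters.
\item[(A3)] The Cayley graph is the $1$-skeleton of a $\mathrm{CAT}(0)$ cube
complex. We have $u\in I(g)$ if and only if $1$ is separated from $g$ by the
hyperplane dual to $(1,u)$ or the one dual to $(1,u^{-1})$. The endpoints of all
edges dual to these two hyperplanes lie in the subgroup generated by $u$ and the
generators commuting with $u$, and these edges are labelled $u$.
\end{enumerate}

Let $L$ be a flag complex, and assign a finite non-empty set of generators to
each of its vertices. Let $A$ be the right-angled Artin group in which two
generators commute exactly when their vertices are equal or adjacent. For a
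simplex $\sigma$, write $A_\sigma$ for the free abelian subgroup generated by the
generators at the vertices of $\sigma$.

Let $L_v$ be the closed star of $v$ in the barycentric subdivision of $L$. For a
point $p\in L$, the set $\sigma(p)=\{v:p\in L_v\}$ is a simplex of $L$.

\begin{definition}[Basic construction, \cite{Dav}]
Put $U(A,L)=(A\times L)/{\sim}$, where $(g,p)\sim(g',p)$ if and only if
$g^{-1}g'\in A_{\sigma(p)}$. The images of the sets $\{g\}\times L$ are called
\emph{chambers}. With the cells coming from the barycentric subdivision of $L$,
this is an $A$-complex. Its cell stabilisers are conjugates of the groups
$A_\sigma$.
\end{definition}

\begin{lemma}\label{lem:chambers}
If $\widetilde H_i(L)=0$, then $\widetilde H_i(U(A,L))=0$.
\end{lemma}

\begin{proof}
Let $U_n$ be the union of the chambers $\{g\}\times L$ with $g$ of length at most
$n$, so that $U_0=L$. Suppose that $g$ has length $n\geq1$. By (A2), the vertices
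carrying last letters of $g$ form a non-empty simplex $\sigma$. By (A1), the
chamber of $g$ meets $U_{n-1}$ in $\bigcup_{v\in\sigma}L_v$, and meets the other
chambers of length $n$ only inside $U_{n-1}$. This union is contractible, since
every intersection of its members is a cone. Hence $H_i(U_n,U_{n-1})$ is a direct
sum of copies of $\widetilde H_i(L)$, and the lemma follows by induction and a
passage to the limit.
\end{proof}

\subsection{The groups \texorpdfstring{$G_0$ and $G$}{G0 and G}}

Assign three generators $a_v,b_v,z_v$ to each vertex $v$ of $M$, and let
$\Lambda$ be the resulting right-angled Artin group. Let $\Lambda^+$ be the
larger right-angled Artin group with additional generators $s_j$, for $j\in\Z$,
where $s_j$ commutes only with the generators $z_v$ for $v\in\Theta_j$.

Every generator of $\Lambda^+$ belongs to a vertex of $M^+$, and we define its
stage to be the stage of that vertex. A set of pairwise commuting generators has
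at most $9$ elements, and its vertices span a simplex of $M^+$. The translation
$\tau$ permutes the generators, so we can form
$\Lambda\rtimes\la\tau\ra\leq\Lambda^+\rtimes\la\tau\ra$.

Let $e_1,e_2$ be the standard basis of $\Z^2$, and put
\[
T=\begin{pmatrix}0&-1\\1&18\end{pmatrix}\in\mathrm{SL}_2(\Z),\qquad q=e_1.
\]
The eigenvalues of $T$ are $(9+4\sqrt5)^{\pm1}$, and $q$ is not an eigenvector.
Since $9+4\sqrt5>17$, there is $\varepsilon>0$ such that
\begin{equation}\label{eq:growth}
\|T^jq\|\geq\varepsilon\,17^{|j|}\qquad\text{for all }j\in\Z.
\end{equation}

\begin{definition}[Height and level]
The \emph{height} $\phi\colon\Lambda^+\to\Z^2$ and the \emph{level}
$\chi\colon\Lambda^+\rtimes\la\tau\ra\to\Z$ are the homomorphisms given by
\begin{gather*}
\phi(a_v)=T^{k(v)}e_1,\qquad\phi(b_v)=T^{k(v)}e_2,\qquad\phi(z_v)=\phi(s_j)=0,\\
\chi(a_v)=\chi(b_v)=\chi(\tau)=0,\qquad\chi(z_v)=\chi(s_j)=1.
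\end{gather*}
\end{definition}

We have $\phi(\tau g\tau^{-1})=T\phi(g)$. Therefore $\Lambda^+\rtimes\la\tau\ra$
acts affinely on $\Z^2$, by $g\tau^j\cdot w=\phi(g)+T^jw$. Let $G_0$ be the
stabiliser of $q$ in $\Lambda\rtimes\la\tau\ra$. It contains
$N=\ker(\phi|_\Lambda)$, and $G_0/N\cong\la\tau\ra$ because
$\phi(\Lambda)=\Z^2$. In particular, $G_0$ contains the finitely generated
right-angled Artin group
\[
A_\Theta=\la z_v:v\in\Theta_0\ra.
\]
Our example is the HNN extension
\[
G=\la\,G_0,s\mid sz_v=z_vs\ \text{ for }v\in\Theta_0\,\ra
=G_0*_{A_\Theta}(A_\Theta\times\la s\ra).
\]
Sending $s$ to $s_0$ defines a homomorphism $G\to\Lambda^+\rtimes\la\tau\ra$
whose image fixes $q$. We use it to define $\chi$ on $G$.

\begin{lemma}\label{lem:G0}
The complex $U=U(\Lambda,M)$ is an acyclic cocompact $G_0$-complex. Each cell
stabiliser is a finitely generated free abelian group containing an element of
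level $1$.
\end{lemma}

\begin{proof}
It is acyclic by Lemma~\ref{lem:chambers}. The group $\Lambda\rtimes\la\tau\ra$
acts on it by
\[
g\tau^j\cdot[g',p]=[g\tau^jg'\tau^{-j},\ \tau^jp].
\]
For each simplex $\sigma$ we have $\phi(\Lambda_\sigma)=\Z^2$, so $N$ is
transitive on $\Lambda/\Lambda_\sigma$. Thus $N\backslash U=M$, and
$G_0\backslash U=M/\la\tau\ra$ is compact. As $\la\tau\ra$ permutes the cells of
$M$ freely, the cell stabilisers in $G_0$ have the form
$g(N\cap\Lambda_\sigma)g^{-1}$ with $g\in\Lambda$. Such a group is free abelian
of finite rank, and contains $gz_vg^{-1}$ for $v\in\sigma$.
\end{proof}

\begin{proposition}\label{prop:FL}
The group $G$ is of type $FL$. In particular, it is finitely generated and
torsion-free.
\end{proposition}

\begin{proof}
The group $G_0$ is of type $FL$ by Lemma~\ref{lem:G0} and
Proposition~\ref{prop:serre}, and $A_\Theta$ is of type $F$. Now apply
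Proposition~\ref{prop:serre} to the Bass--Serre tree of the HNN extension.
\end{proof}

From now on, $Q$ is a finitely generated torsion-free group and
$\Gamma=G\times Q$. We extend $\chi$ and the homomorphism to
$\Lambda^+\rtimes\la\tau\ra$ over $\Gamma$ by making them trivial on $Q$.

\begin{proposition}\label{prop:nov}
For every field $\F$, we have $H_i(\Gamma;\Nov)=0$ for $i\leq2$.
\end{proposition}

\begin{proof}
All homology groups in this proof have coefficients in $\Nov$. By
Lemmas~\ref{lem:novikov} and~\ref{lem:G0}, the groups $G_0$ and
$A_\Theta\times\la s\ra$ have no homology. The complex $U(A_\Theta,\Theta_0)$ is
connected by Lemma~\ref{lem:chambers}, and its stabilisers are abelian and
contain elements of level $1$. So $H_i(A_\Theta)=0$ for $i\leq1$, by
Lemma~\ref{lem:novikov}. The Mayer--Vietoris sequence of the amalgam gives
$H_i(G)=0$ for $i\leq2$. The Lyndon--Hochschild--Serre spectral sequence for the
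normal subgroup $G$ of $\Gamma$ completes the proof.
\end{proof}

\section{Projection to the link}\label{sec:link}

Let $X$ be the Cayley graph of $\Lambda^+$, with metric $d_X$. The group $\Gamma$
acts on $X$ through $\Lambda^+\rtimes\la\tau\ra$, where $g\tau^j$ takes $g'$ to
$g\tau^jg'\tau^{-j}$. Define the orbit map $\pi\colon\Gamma\to\Lambda^+$ by
$\pi(g)=g\cdot1$. It preserves levels, and so
\begin{equation}\label{eq:far}
d_X(1,\pi(g))\geq\chi(g).
\end{equation}

Choose a finite generating set for $\Gamma$ consisting of $s$, generators of
$G_0$ and generators of $Q$. By including one element $z_v$ and multiplying the
other generators of $G_0$ by its powers, we arrange that all generators have
level $0$ or $1$. For each generator $g$ fix an edge path in $X$ from $1$ to
$\pi(g)$. For $g=s$ we take the edge $(1,s_0)$, and otherwise we use only edges
labelled by generators of $\Lambda$. Let $E$ bound the lengths of these paths.
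Then $\pi$ is $E$-Lipschitz.

\subsection{A simplicial projection}

Our substitute for the Lipschitz projection to a link in \cite[\S4]{BKS} sends an
element to one of its first letters.

\begin{lemma}\label{lem:deep}
Let $D\geq1$ be an integer, and let $g\in\Lambda^+$ satisfy $d_X(1,g)>9D$. Then
there is a generator that lies in $I(g')$ for every $g'$ with $d_X(g,g')\leq D$.
\end{lemma}

\begin{proof}
Order the $d_X(1,g)$ hyperplanes separating $1$ from $g$ by declaring $W<W'$ if
$W$ separates $1$ from $W'$. Incomparable hyperplanes cross, so antichains have
at most $9$ elements. By Dilworth's theorem there is a chain with more than $D$
elements, and we may assume that its first element $W$ is minimal. Then $W$ is
dual to an edge $(1,u^{\pm1})$. A path starting at $g$ must cross all the other
hyperplanes of the chain before it crosses $W$. Hence $W$ separates $1$ from
every $g'$ with $d_X(g,g')\leq D$, and $u\in I(g')$ by (A3).
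\end{proof}

\begin{proposition}\label{prop:mu}
If $c>9E\ell$, then for every $r$ there is a simplicial map
\[
\mu\colon\Rips_\ell(\Gamma(r,c))\longrightarrow M^+
\]
that sends each vertex $g$ to the vertex of some generator in $I(\pi(g))$.
\end{proposition}

\begin{proof}
By \eqref{eq:far}, Lemma~\ref{lem:deep} applies to $\pi(g)$ with $D=E\ell$. Let
$u(g)$ be a generator that it provides, and let $\mu(g)$ be the vertex of $u(g)$.
If $\{g_0,\dots,g_n\}$ is a simplex, then every $u(g_i)$ lies in $I(\pi(g_0))$.
These generators commute by (A2), so their vertices span a simplex of $M^+$.
\end{proof}

\subsection{Short words see few stages}

The next estimate is the analogue of the bound in \cite{BKS} on the heights that
a loop can detect. It is the reason for twisting by $T$.

\begin{proposition}\label{prop:range}
There is a constant $C'$ with the following property. Let $g\in\Gamma$ and
$u\in I(\pi(g))$. Then either $u=s_0$, or $u$ is a generator of $\Lambda$ and
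\[
17^{|k(u)|}\leq C'(|g|+1).
\]
\end{proposition}

\begin{proof}
Define the \emph{local height} of an edge $(w,wu)$ of $X$, where $u$ is any
generator, to be
\[
T^{-k(u)}\big(\phi(w)-q\big)\in\Z^2.
\]
Suppose that $g'\tau^j$ fixes $q$, that is, $\phi(g')=q-T^jq$. Then it multiplies
$\phi(w)-q$ by $T^j$, and it adds $j$ to the stage of each edge label. Hence the
action of $\Gamma$ preserves local heights.

Concatenating translates of the fixed paths and their reverses, we obtain a path
$\gamma$ from $1$ to $\pi(g)$ of length at most $E|g|$. Its edges lie in a finite
set of $\Gamma$-orbits that does not depend on $g$. So their local heights have
norm at most a constant $C_1$. Moreover, every edge of $\gamma$ labelled by some
$s_j$ is a translate of $(1,s_0)$, and so has local height $-q$.

Now let $u\in I(\pi(g))$. By (A3), the path $\gamma$ contains an edge $(w,wu)$,
traversed in one direction or the other, such that $w$ lies in the subgroup
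generated by $u$ and the generators commuting with $u$. By (A1), $w$ is a word of
length at most $E|g|$ in these generators.

If $u=s_j$, all these generators have height zero. The local height of the edge
is then $-T^{-j}q$. It must equal $-q$, and \eqref{eq:growth} forces $j=0$.

Otherwise, each of these generators has height either $0$ or $T^{k'}e_i$, where
$|k'-k(u)|\leq1$. Hence $\|T^{-k(u)}\phi(w)\|\leq C_2|g|$ for a constant $C_2$.
It follows that $\|T^{-k(u)}q\|\leq C_1+C_2|g|$, and we conclude using
\eqref{eq:growth}.
\end{proof}

\subsection{A cycle detected by a nilpotent group}

For $k\geq1$, consider the full subcomplexes
\[
L=M_{[0,1]}\cup(s_0*\Theta_0)\ \subset\ M_k^+=M_{[-k,k]}\cup(s_0*\Theta_0)
\]
of $M^+$. We will use the usual description of the class of a central extension
$1\to A\to\widetilde B\to B\to1$. If a $\widetilde B$-connection has curvature
$\kappa$ with values in $A$, then its reduction to $B$ is flat, and $\kappa$
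represents, up to sign, the pullback of the extension class in $H^2(B;A)$.

\begin{proposition}\label{prop:detect}
Let $\F$ be a field and $k\geq1$. There are an $\F$-nilpotent group $B$ of length
$4^k$, a map $f_k\colon M_k^+\to K(B,1)$, and a $2$-cycle $\zeta$ in $L$, such
that $(f_k)_*[\zeta]\neq0$ in $H_2(B;\F)$.
\end{proposition}

\begin{proof}
Let $J$ be the ideal generated by $\mathsf x,\mathsf y$ in the ring
$\F\la\!\la\mathsf x,\mathsf y\ra\!\ra$ of non-commutative power series. We use
the Magnus homomorphism $F\to1+J$ given by $x\mapsto1+\mathsf x$ and
$y\mapsto1+\mathsf y$ \cite{Mag}.

Recall that a non-trivial reduced word of length $\lambda$ does not map into
$1+J^{\lambda+1}$. Indeed, for $i\neq0$ the first non-constant term of
$(1+\mathsf x)^i$ has degree at most $|i|$, in every characteristic. Choose this
first term from each syllable of the word. The product is a monomial of degree at
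most $\lambda$ that arises in no other way, so its coefficient is non-zero.

Let $n$ be maximal such that $\psi^k(x)$ and $\psi^k(y)$ both map into $1+J^n$.
Then $2\leq n\leq4^k$. Put
\[
\widetilde B=(1+J)/(1+J^{n+1}),\qquad B=(1+J)/(1+J^n),\qquad A=J^n/J^{n+1}.
\]
Thus $\widetilde B$ is a central extension of $B$ by the vector space $A$. The
images of the groups $1+J^i$ show that $B$ is $\F$-nilpotent of length $4^k$.

The complex $M_{[-k,k]}$ deformation retracts onto $\Theta_k$. Hence the Magnus
homomorphism gives a flat $\widetilde B$-connection on it, for which the two
petals of $\Theta_0$ have holonomies $\psi^k(x)$ and $\psi^k(y)$. Both lie in
$A$, and at least one is non-trivial. We may choose the connection to be trivial
on a maximal tree of $\Theta_0$, so that it has values in $A$ on all of
$\Theta_0$. Extend it to $M_k^+$ by giving the value $1$ to the edges at $s_0$.
Its curvature $\kappa$ takes values in $A$ and vanishes on $M_{[-k,k]}$. Let
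$f_k$ be the map determined by the reduction to $B$.

Take a petal of $\Theta_0$ with non-trivial holonomy. It bounds a $2$-chain in
$M_{[0,1]}$, because $\psi$ is zero on first homology. It also bounds its cone.
The difference of these two chains is a cycle $\zeta$ in $L$, and $\kappa(\zeta)$
is, up to sign, the holonomy of the petal. So the extension class takes a
non-zero value on $(f_k)_*[\zeta]$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ is of type $FL$ by Proposition~\ref{prop:FL}. Suppose that
$\Gamma=G\times Q$ is of type $FH_3(R)$. By Lemma~\ref{lem:normal} it is of type
$FH_3(\F)$ for a field $\F$. By Proposition~\ref{prop:nov}, all the hypotheses of
Section~\ref{sec:obstruction} hold.

Write $z_{s_0}$ for the element $s$. Then each vertex $v$ of the finite complex
$L$ has an element $z_v\in\Gamma$ of level $1$, and the elements at adjacent
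vertices commute. Put $\ell_0=3\max_{v\in L}|z_v|$, and let $\ell$ and $C$ be
given by Theorem~\ref{thm:obstruction}. Let $k$ be large and put $c=4^k$.

\smallskip
\emph{The map.} Since $c>9E\ell$, Proposition~\ref{prop:mu} provides a simplicial
map
\[
\mu\colon\Rips_\ell\big(\Gamma(Cc^2,c)\big)\longrightarrow M^+.
\]
As $k$ is large, we have $C'(C\cdot16^k+1)<17^k$. By
Proposition~\ref{prop:range}, every vertex in the image of $\mu$ is either $s_0$
or a vertex $v$ of $M$ with $|k(v)|<k$. Therefore $\mu$ takes values in the full
subcomplex $M_k^+$. Let $B$, $f_k$ and $\zeta$ be as in
Proposition~\ref{prop:detect}, and put $f=f_k\mu$.

\smallskip
\emph{The chain.} Put $m=Cc$. In the Euclidean space with one coordinate for each
vertex of $L$, let $O$ be the union of the cubes $[0,m]^\sigma$ over the
simplices $\sigma$ of $L$. Let $O'\subset O$ consist of the points whose largest
coordinate is $m$. Then $O$ is contractible, and division by the sum of the
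coordinates is a homeomorphism $\nu\colon O'\to L$. Subdivide $O$ into unit cubes
and triangulate these compatibly, without new vertices. Then $O'$ is a
subcomplex.

Send a vertex $(m_v)$ of $O$ to the element $\prod_vz_v^{m_v}$ of $\Gamma$. This
element has level $\sum_vm_v$. Its length is at most $\ell_0m$, since $L$ has
dimension $2$, and $\ell_0m\leq c^2$ for large $k$. We obtain a simplicial map
\[
\iota\colon O\longrightarrow\Rips_{\ell_0}\big(\Gamma(c^2,0)\big)
\qquad\text{with}\qquad
\iota(O')\subset\Rips_{\ell_0}\big(\Gamma(c^2,Cc)\big).
\]
Choose a simplicial cycle $\zeta'$ in $O'$ with $\nu_*[\zeta']=[\zeta]$. It
bounds a $3$-chain in $O$. Let $Z$ be the image of this chain under $\iota$, so
that $\partial Z=\iota_\sharp\zeta'$.

\smallskip
\emph{The contradiction.} For a vertex $(m_v)$ of $O'$, the element
$\pi\iota((m_v))$ is the same product of commuting generators, now read in
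$\Lambda^+$. Its first letters are exactly the $z_v$ with $m_v>0$. It follows
that, for each simplex $\sigma$ of $L$, both $\mu\iota$ and $\nu$ carry
$O'\cap[0,m]^\sigma$ into $\sigma$. The straight line homotopy shows that these
two maps $O'\to L$ are homotopic. Hence
\[
f_*[\partial Z]=(f_k)_*(\mu\iota)_*[\zeta']=(f_k)_*[\zeta]\neq0.
\]
Since $B$ is $\F$-nilpotent of length $c$, this contradicts
Theorem~\ref{thm:obstruction}.
\end{proof}

\section{Concluding remarks}\label{sec:con}

We first deduce the corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:many}]
Leary \cite{Lea} constructs continuum many pairwise non-isomorphic groups $Q$
that act freely and cocompactly on acyclic complexes; see also \cite[\S3]{BKS}.
They are of type $FL$, and hence so are the products $G\times Q$. No such product
is of type $FH_3$, by Theorem~\ref{thm:main}. A countable group has only
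countably many finitely generated subgroups, so the products fall into continuum
many isomorphism classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
Suppose that $G=H/P$, where $H$ is finitely presented and $P$ is superperfect.
Let $Y$ be the cover of a finite presentation complex for $H$ corresponding to
$P$. Then $H_1(Y)=0$. Since $G$ is of type $FP_3$, the $\Z G$-module $H_2(Y)$ is
finitely generated \cite[VIII.4]{Bro}. By Hopf's exact sequence
\[
\pi_2(Y)\longrightarrow H_2(Y)\longrightarrow H_2(P)\longrightarrow0,
\]
every class in $H_2(Y)$ is spherical. We can therefore kill $H_2(Y)$ by attaching
finitely many free orbits of $3$-cells. Thus $G$ is of type $FH_3$, contrary to
Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hnn}]
By Lemma~\ref{lem:G0} and Proposition~\ref{prop:serre}, the group $G_0$ acts
freely and cocompactly on an acyclic complex. The group $G$ is an HNN extension
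of $G_0$ over $A_\Theta$.
\end{proof}

A group of type $FL$ and cohomological dimension at most $2$ does act freely and
cocompactly on an acyclic complex. Its relation module is stably free, so it
becomes free after adding trivial generators, and one attaches $2$-cells along a
basis. We have made no attempt to minimise the dimension of $G$, and so we ask:

\begin{question}
Is there a group of type $FL$ and cohomological dimension $3$ that is not of type
$FH_3$?
\end{question}

Our obstruction lives in degree $3$, and it would be interesting to know whether
new obstructions appear in each higher degree.

\begin{question}
For $n\geq3$, is there a group of type $FL$ that is of type $FH_n$ but not of
type $FH_{n+1}$?
\end{question}

Finally, Leary's infinitely presented Poincar\'e duality groups \cite{Lea} are
obtained from the reflection group trick, whose input is an acyclic cover of a
finite complex. No such cover exists for $G$.

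\begin{question}
Is every Poincar\'e duality group of type $FH_3$?
\end{question}

\end{document}
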